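\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\usepackage[margin=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\renewcommand{\l}{\lambda}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The Zilber--Pink problem for three orbits]{The Zilber--Pink problem for three marked orbits in a family of polynomials}
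\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37P30; Secondary 37F46, 11G50}
\keywords{families of polynomials; unlikely intersections; grand orbits; Green functions}

\begin{abstract}
Let $f_t(z)=z^d+t$ and let $a_1,a_2,a_3$ be algebraic numbers with distinct $d$-th powers. For $d\ge 3$, we prove that there are only finitely many parameters at which these points satisfy two independent orbit relations. The same holds for $d=2$, except possibly when one of the squares $a_i^2$ is real and the other two are complex conjugates. This is a dynamical analogue, for three points, of theorems of Bombieri--Masser--Zannier and Barroero--Capuano. We also obtain versions for general one-parameter families of polynomials. The main step is a local finiteness theorem, valid at every place, for the parameters at which three escaping orbits collide.
\end{abstract}

\maketitle

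\section{Introduction}

\subsection{Notation}
We fix an integer $d\ge2$ and regard $\Qbar$ as a subfield of $\C$. By a \emph{family of polynomials} we mean
\begin{equation}\label{eq:family}
f_t(z)=z^d+\sum_{j=0}^{d-2}c_j(t)z^j\in\Qbar[t][z],
\end{equation}
and $f_\l$ denotes its specialization at $t=\l$. Two points $x,y$ lie in the same \emph{grand orbit} of $f_\l$ if $f_\l^m(x)=f_\l^n(y)$ for some $m,n\ge0$. A polynomial is \emph{exceptional} if it is conjugate to $z^d$ or to plus or minus a Chebyshev polynomial. We call the family \emph{non-exceptional} if only finitely many $f_\l$ are exceptional. This excludes only certain constant families, because there are finitely many monic centered exceptional polynomials of degree $d$.

A \emph{marked point} is a polynomial $a_i(t)\in\Qbar[t]$. We write $a_{i,n}(t):=f_t^n(a_i(t))$, and we say that $a_i$ is \emph{active} if $\deg a_{i,n}\to\infty$. Two active points are \emph{dependent} if there are infinitely many $\l$ at which both are preperiodic, and \emph{independent} otherwise. Baker and DeMarco \cite[Theorem~1.3]{BD13} showed that dependence amounts to an identity $a_{1,m}=P_t(a_{2,n})$, where $P_t$ commutes with an iterate of $f_t$.

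\subsection{Two relations on a one-parameter family}
Bombieri, Masser and Zannier \cite{BMZ99} and Maurin \cite{Mau08} proved that multiplicatively independent functions on a curve satisfy two independent multiplicative relations at only finitely many points. Barroero and Capuano \cite{BC16} proved the corresponding statement for points on the Legendre family of elliptic curves. Their theorem extends that of Masser and Zannier \cite{MZ10}, in which both relations are torsion conditions. All these results are cases of the Zilber--Pink conjecture; see \cite{Zan12}.

The Masser--Zannier theorem has a well-known dynamical counterpart.

\begin{theorem}[Baker--DeMarco \cite{BD11}]\label{thm:BD}
Two complex numbers $a,b$ are simultaneously preperiodic under $z^d+\l$ for infinitely many $\l$ if and only if $a^d=b^d$.
\end{theorem}

To obtain a counterpart of the Barroero--Capuano theorem, one must allow every relation of the form $a_{i,m}(\l)=a_{j,n}(\l)$. For three marked points, two independent relations can occur in the following ways:
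\begin{itemize}
\item[(A)] two of the points are preperiodic;
\item[(B)] one point is preperiodic, and the other two lie in one grand orbit;
\item[(C)] all three points lie in one grand orbit.
\end{itemize}
We let $Z_f(a_1,a_2,a_3)$ be the set of $\l\in\Qbar$ for which (A), (B) or (C) holds. The Zilber--Pink principle predicts that this set is finite when the points are pairwise independent; compare \cite[\S1.4]{GNY18} and \cite{DGKNTY19}.

In the classical theorems, the first step is a bound for the height of the parameter. For a single dynamical relation, such a bound is conjectured in \cite{DGKNTY19}, and it is open even for constant points in the family $z^2+t$. The difficulty lies with relations such as $f_\l^n(a)=f_\l^n(b)$. They say only that two canonical heights are equal, so they give neither bounded height nor small height. We show that two such relations among three points do force small height.

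\subsection{Our main results}

\begin{theorem}\label{thm:main}
Let $f_t(z)=z^d+t$ and let $a_1,a_2,a_3\in\Qbar$. If $d=2$, we exclude the case in which one of $a_1^2,a_2^2,a_3^2$ is real and the other two are non-real complex conjugates. Then $Z_f(a_1,a_2,a_3)$ is infinite if and only if $a_i^d=a_j^d$ for some $i\ne j$.
\end{theorem}

Thus the problem is settled for all algebraic points when $d\ge3$, and in particular for all real algebraic points when $d=2$. For general families we prove the following.

\begin{theorem}\label{thm:general}
Let $f_t$ be a non-exceptional family and let $a_1,a_2,a_3$ be active marked points. Assume that:
\begin{itemize}
\item[(I)] for large $n$, the leading coefficient of each $a_{i,n}$ is a root of unity; and
\item[(II)] the Julia set of $f_\l$ lies in a line or a circle for only finitely many $\l\in\C$.
\end{itemize}
Then $Z_f(a_1,a_2,a_3)$ is infinite if and only if two of the points are dependent.
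\end{theorem}

Both theorems rest on a result about the set of \emph{simultaneous collisions}
\[
C_f(a_1,a_2,a_3):=\{\l\in\Qbar\colon a_{1,n}(\l)=a_{2,n}(\l)=a_{3,n}(\l)\text{ for some }n\ge0\},
\]
for which hypothesis (II) is not needed.

\begin{theorem}\label{thm:collision}
Let $f_t$ be a non-exceptional family and let $a_1,a_2,a_3$ be pairwise independent active marked points.
\begin{itemize}
\item[(1)] For every finite set of primes, only finitely many elements of $C_f(a_1,a_2,a_3)$ are integral outside that set.
\item[(2)] Suppose that, for large $n$, either the three degrees $\deg a_{i,n}$ are not all equal, or the leading coefficients of $a_{2,n}/a_{1,n}$ and $a_{3,n}/a_{1,n}$ are multiplicatively dependent. Then $C_f(a_1,a_2,a_3)$ is finite.
\end{itemize}
\end{theorem}

\subsection{Connections with earlier work}
Theorem~\ref{thm:collision}(2) says that the polynomials
\[
\gcd\left(a_{2,n}-a_{1,n},\ a_{3,n}-a_{1,n}\right),\qquad n\ge0,
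\]
have finitely many roots altogether. It is therefore a dynamical form of the theorem of Ailon and Rudnick \cite{AR04}. In the dynamical GCD theorems of Hsia--Tucker \cite{HT17} and Ghioca--Shadgar \cite{GS26}, the orbits are required to hit a target which is not iterated. Small height then follows from the functional equation of the canonical height. A similar mechanism governs the work of Ghioca and Nguyen \cite{GN18} on intersections with \emph{periodic} subvarieties.

The paper \cite{DGKNTY19} proves bounded height for $f_\l^m(a)=f_\l^n(b)$ in the family $z^2+t$ when exactly one of $a,b$ is an algebraic integer. It does so by relating collisions to roots of unity through $p$-adic B\"ottcher coordinates, building on \cite{Ing13}. We use the same relation. Schmidt \cite{Sch20} combined it with the Galois action on roots of unity to study curves meeting the grand orbit of one \emph{fixed} point under one polynomial. Here the grand orbit varies with the parameter.

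\subsection{Strategy and plan of the paper}
Let $g_{i,v}(\l)$ be the $v$-adic escape rate of $a_i(\l)$. At a simultaneous collision the three escape rates coincide. We prove that, for each place $v$ and each $\epsilon>0$, this common value is at least $\epsilon$ for only finitely many collisions. Summing over the places gives small height, and then equidistribution applies.

Section~\ref{sec:examples} contains examples and lists the cases that we leave open. Section~\ref{sec:setup} collects the known results we need. In Section~\ref{sec:rigidity} we prove rigidity properties of the complex escape rates. In Section~\ref{sec:arch} we use them to show that three escape rates cannot agree along an arc on which they are positive. We complexify the arc and analyze the boundary of the resulting analytic curve. Unlike the bialgebraic curves of \cite{Sch20,Sal26}, this curve is not known to be algebraic. Section~\ref{sec:nonarch} treats the finite places, and Section~\ref{sec:proofs} completes the proofs.

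\section{Examples and comments on the hypotheses}\label{sec:examples}

\begin{example}
Three escaping orbits can collide. Take $f_t(z)=z^2+t$ and
\[
a_1^2=0,\qquad a_2^2=-2,\qquad a_3^2=-1+\sqrt{-3}.
\]
At $\l=1$, all three points reach $5$ after three steps. So the local statement described above can only assert finiteness.
\end{example}

\begin{example}
Two escape rates can agree along an arc: for $z^2+t$ and $a_3=\overline{a_2}$, they agree on all of $\R$. In an exceptional family even three can agree. For $f_t(z)=z^d$, the marked points
\[
(t+i)(t+2i),\qquad (t-i)(t+2i),\qquad (t+i)(t-2i)
\]
have the same positive escape rate at every real parameter.
\end{example}

\begin{example}
Let $f\in\Qbar[z]$ be monic, centered and non-exceptional, and let $b_1,b_2,b_3\in\Qbar$ be distinct. The marked points $t+b_i$ of the constant family $f$ are pairwise independent. Indeed, otherwise Proposition~\ref{prop:equi}(a) would make the Julia set invariant under a nonzero translation. Hence only finitely many $x\in\Qbar$ satisfy
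\[
f^n(x+b_1)=f^n(x+b_2)=f^n(x+b_3)\quad\text{for some }n.
\]
\end{example}

\begin{remark}
We expect finiteness in the following cases too, but we do not prove it.
\begin{itemize}
\item In the quadratic case excluded from Theorem~\ref{thm:main}, the preperiodic parameters of one point may all be real, while the other two escape rates agree on $\R$. Theorem~\ref{thm:collision} still applies there.
\item If the two leading coefficients $w_2,w_3$ in Theorem~\ref{thm:collision}(2) are multiplicatively independent, then primes dividing both $w_2^{d^n}-1$ and $w_3^{d^n}-1$ could occur in the denominator of $\l$. We then obtain only part~(1).
\item With four marked points, the two relations may involve disjoint pairs. Our method does not cover this configuration.
\end{itemize}
\end{remark}

\section{Technical setup and known results}\label{sec:setup}

From now on, $f_t$ is non-exceptional and $a_1,a_2,a_3$ are active and pairwise independent. These properties are preserved by Galois conjugation and by passing to iterates of the points. Replacing each $a_i$ by $a_{i,n}$ for one large $n$ changes neither $Z_f$ nor $C_f$. So we assume
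\[
e_i:=\deg a_i>\max\{0,\deg c_0,\dots,\deg c_{d-2}\},
\]
and we let $\kappa_i$ be the leading coefficient of $a_i$. Then $a_{i,n}$ has leading term $(\kappa_it^{e_i})^{d^n}$.

Let $L$ be a number field containing all the coefficients. Let $S$ be a finite set of places of $L$, including the archimedean ones, such that all the coefficients lie in the ring $\cO_S$ of $S$-integers and $d,\kappa_1,\kappa_2,\kappa_3\in\cO_S^\times$. For each place $v$ we fix an embedding $\Qbar\subset\C_v$ over $L$.

\subsection{Green functions and heights}
We put
\[
G_{\l,v}(z):=\lim_{n\to\infty}d^{-n}\log^+|f_\l^n(z)|_v,\qquad g_{i,v}(\l):=G_{\l,v}(a_i(\l)).
\]
The difference $g_{i,v}(\l)-e_i\log^+|\l|_v$ is bounded on $\C_v$, and it vanishes if $v\notin S$. If $O(\l)$ is the Galois orbit of $\l\in\Qbar$ over $L$, the canonical height of $a_i(\l)$ under $f_\l$ is
\begin{equation}\label{eq:height}
h_i(\l)=\sum_v\frac{[L_v:\Q_v]}{[L:\Q]}\cdot\frac1{|O(\l)|}\sum_{\l'\in O(\l)}g_{i,v}(\l')=e_ih(\l)+O(1),
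\end{equation}
where $h$ is the Weil height. It vanishes exactly when $a_i(\l)$ is preperiodic.

Over $\C$ we omit $v$, and we write $J_\l$ for the Julia set of $f_\l$. The following facts are standard; see \cite[\S2]{BD13}. The function $G_\l(z)$ is jointly continuous and equals $\log^+|z|+O(1)$, locally uniformly in $\l$. Its Laplacian in $z$ has support $J_\l$. The set $M_i:=\{g_i=0\}$ is compact with connected complement, and $g_i/e_i$ is its Green function. The measure $\mu_i:=\frac1{2\pi}\Delta g_i$ has support $\partial M_i$. Every neighborhood of a point of $\partial M_i$ contains infinitely many parameters at which $a_i$ is \emph{prerepelling}, that is, lands on a repelling cycle.

\begin{proposition}\label{prop:equi}
Let $\l_k\in\Qbar$ be distinct, with $h_i(\l_k)\to0$.
\begin{itemize}
\item[(a)] The sets $O(\l_k)\subset\C$ equidistribute with respect to $\mu_i/e_i$.
\item[(b)] If $j\ne i$, then $h_j(\l_k)$ does not tend to $0$.
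\end{itemize}
\end{proposition}

Part (a) holds for any active point. It is the equidistribution theorem \cite[Theorem~7.52]{BR10}, as applied in \cite{BD11,GHT13}. For (b), by \cite[Theorem~6.0.1]{GS26}, two active points with a common sequence of small parameters have the same preperiodic parameters. This would contradict independence.

\subsection{B\"ottcher coordinates}\label{subsec:bottcher}
The B\"ottcher coordinate is
\begin{equation}\label{eq:bottcher}
\phi_t(z)=z\prod_{k\ge0}\left(\frac{f_t^{k+1}(z)}{f_t^k(z)^d}\right)^{1/d^{k+1}},
\end{equation}
where the roots are given by the binomial series. It satisfies $\phi_t\circ f_t=\phi_t^d$, the right side being a $d$-th power. For $|z|_v$ large we have $\log|\phi_t(z)|_v=G_{t,v}(z)$.

At a finite place we need an explicit domain of convergence. Let
\[
R(t):=\max\{1,|c_0(t)|_v,\dots,|c_{d-2}(t)|_v\},
\]
and suppose that
\begin{equation}\label{eq:domain}
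|z|_v\ge C\cdot R(t),\quad\text{where } C>|d|_v^{-2}.
\end{equation}
Then $|f_t^k(z)|_v=|z|_v^{d^k}$, and the $k$-th quotient in \eqref{eq:bottcher} is within $C^{-d^k}$ of $1$. The $j$-th coefficient of the binomial series has absolute value at most $|d|_v^{-(k+2)j}\le|d|_v^{-2d^kj}$. So the $k$-th factor is within $(C|d|_v^2)^{-d^k}$ of $1$, and the product converges uniformly on \eqref{eq:domain}.

Substituting the marked points, we obtain series
\begin{equation}\label{eq:Phi}
\Phi_i(t):=\phi_t(a_i(t))\in\kappa_it^{e_i}\left(1+t^{-1}\cO_S[[t^{-1}]]\right).
\end{equation}
They converge for $|t|_v$ large, and for all $|t|_v>1$ if $v\notin S$. There they satisfy $\log|\Phi_i|_v=g_{i,v}$ and $\phi_t(a_{i,n}(t))=\Phi_i(t)^{d^n}$.

\subsection{Results from complex analysis}
We will use the following theorems.
\begin{itemize}
\item[(T1)] (Levin \cite{Lev90}.) Let $J$ be the Julia set of a non-exceptional polynomial, and let $D$ be a disc centered on $J$. Every compact family of nonconstant holomorphic maps $\sigma\colon D\to\C$ with $\sigma^{-1}(J)=D\cap J$ is finite.
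\item[(T2)] (Becker--Bergweiler \cite{BB93}.) A polynomial whose B\"ottcher coordinate is an algebraic function is exceptional.
\item[(T3)] (Bergweiler--Eremenko \cite{BE09}.) If the preimages of four distinct points under a nonconstant meromorphic function on $\C$ lie on a line, then the function maps this line into a line or a circle.
\item[(T4)] (Alexander \cite{Ale71}; see also \cite{Shi70}.) Let $B\subset\C^2$ be a ball centered on $\R^2$. If a closed analytic curve in $B\setminus\R^2$ is invariant under complex conjugation, then its closure in $B$ is an analytic curve.
\item[(T5)] (Thullen; Remmert--Stein \cite{RS53}.) Let $Y$ be a closed analytic curve in a bidisc $B$, and let $A$ be a closed analytic curve in $B\setminus Y$. Then the closure of $A$ in $B$ is analytic or contains an irreducible component of $Y$.
\item[(T6)] (Painlev\'e.) A relatively closed set of length zero in a plane domain is removable for bounded holomorphic functions.
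\end{itemize}
We also recall that, near any of its zeros, a nonconstant harmonic function equals $\Re(x^k)$ in a suitable holomorphic coordinate $x$.

\section{Rigidity of the complex Green functions}\label{sec:rigidity}

The rescaling in the next lemma goes back to Tan Lei \cite{Tan90}. Its combination with Levin's theorem follows the pattern of \cite{FG22,MS22,JX23}, and global results related to Lemmas~\ref{lem:local} and~\ref{lem:flat} appear in \cite{FG22}. We need local statements, so we give the proofs.

\begin{lemma}\label{lem:rescale}
Suppose $a_{i,m}(\l)$ is a repelling point of period $k$ for $f_\l$. Then there is $\tau\in\C$ with $|\tau|>1$ such that $a_{i,m+kn}(\l+\tau^{-n}w)$ converges locally uniformly to a nonconstant entire function of $w$. In particular, $\l\in\partial M_i$.
\end{lemma}

\begin{proof}
For $t$ near $\l$, let $\chi(t)$ be the multiplier of the continued periodic point. Let $\Psi_t$ be its Poincar\'e function, normalized by $\Psi_t'(0)=1$, so that $f_t^k(\Psi_t(x))=\Psi_t(\chi(t)x)$. Write $a_{i,m}(t)=\Psi_t(\xi(t))$ with $\xi(\l)=0$. As $a_i$ is active, $\xi(t)=b(t-\l)^q+\cdots$ with $b\ne0$. If $\tau^q=\chi(\l)$, the sequence converges to $\Psi_\l(bw^q)$. The limit is unbounded, so $g_i$ does not vanish identically near $\l$.
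\end{proof}

\begin{lemma}\label{lem:local}
If $i\ne j$ and $c>0$, there is no disc $D$ on which $\mu_j=c\mu_i\ne0$. In particular, $M_i\ne M_j$.
\end{lemma}

\begin{proof}
Suppose $D$ exists. Let $\l\in D$ be one of the infinitely many parameters at which $a_i$ is prerepelling and $f_\l$ is non-exceptional. We show that $a_j(\l)$ is preperiodic, which contradicts independence.

Let $m,k,\tau$ be as in Lemma~\ref{lem:rescale}, and let $\psi$ be the limit given there. Put
\[
t_n=\l+\tau^{-n}w,\qquad \eta_n(w)=a_{j,m+kn}(t_n).
\]
The function $u=g_j-cg_i$ is harmonic on $D$. It vanishes at $\l$, which lies in the support of both measures. We have
\[
0\le G_{t_n}(\eta_n(w))=c\,G_{t_n}(a_{i,m+kn}(t_n))+d^{m+kn}u(t_n).
\]
So the last term is harmonic in $w$, locally uniformly bounded below, and zero at $w=0$. By Harnack's inequality it is locally uniformly bounded, and hence so is $\eta_n$.

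Let $\Lambda$ be the compact set of limit functions of the sequence $\eta_n$. For $\eta\in\Lambda$, the function $G_\l\circ\eta-c\,G_\l\circ\psi$ is harmonic. Comparing the supports of the Laplacians, we see that $\eta$ is nonconstant and $\eta^{-1}(J_\l)=\psi^{-1}(J_\l)$. Choose a local inverse of $\psi$ near a point of $J_\l$. Applying (T1) to the maps $\eta\circ\psi^{-1}$ shows that $\Lambda$ is finite.

The operation $\eta(w)\mapsto f_\l^k(\eta(w/\tau))$ maps $\Lambda$ onto itself, so it is a permutation. Thus there is $r\ge1$ with $f_\l^{kr}(\eta(w))=\eta(\tau^rw)$ for all $\eta\in\Lambda$. It follows that each $\eta(0)$ is a repelling fixed point of $f_\l^{kr}$. The bounded orbit of $a_{j,m}(\l)$ under $f_\l^{kr}$ accumulates only at these finitely many fixed points, so it converges to one of them. Since that point is repelling, the orbit lands on it.

Finally, $M_i=M_j$ would give $g_i/e_i=g_j/e_j$.
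\end{proof}

\begin{lemma}\label{lem:flat}
Let $x$ be a holomorphic coordinate identifying an open subset of $\C$ with a disc centered at $0$. If $M_i$ does not meet the half-disc $\Im x>0$, then $M_i$ meets the diameter $\Im x=0$ in a set of length zero.
\end{lemma}

\begin{proof}
Suppose the intersection $E$ has positive length. For almost every $x_0\in E$, the point $x_0$ is a density point of $E$ and $\mu_i(\{|x-x_0|<r\})=O(r)$. The second property follows by differentiating the projection of $\mu_i$ to the real axis. Choose such a point whose parameter $\l$ has $f_\l$ non-exceptional, and translate so that $x_0=0$. We regard $g_i$ and $a_{i,n}$ as functions of $x$.

By Jensen's formula, the mean of $g_i$ on $|x|=r$ is $O(r)$. Since $g_i$ is subharmonic and nonnegative, $g_i(x)\le C|x|$ near $0$. Harnack's inequality in the half-disc gives $g_i(x)\ge c|x|$ for small $x$ on the positive imaginary axis, with $c>0$.

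The upper bound shows that $\log^+|a_{i,n}(d^{-n}w)|\le C|w|+O(1)$. So a subsequence of these functions converges to an entire function $\psi$ of exponential type. Along this subsequence,
\[
G_\l(\psi(w))=\lim d^ng_i(d^{-n}w).
\]
This function is positive and harmonic on the upper half-plane. It vanishes on $\R$ because $0$ is a density point of $E$. Hence it equals $b\Im w$ on the upper half-plane, for some $b>0$.

For $\Im w$ large we deduce $\phi_\l(\psi(w))=\zeta(w)$, where $\zeta(w)=\zeta_0\exp(-\sqrt{-1}\,bw)$ and $|\zeta_0|=1$. Therefore $\psi$ has period $2\pi/b$, and $\psi=P\circ\zeta$ with $P$ holomorphic on $\C^\ast$. As $\psi$ has exponential type, $P$ is a Laurent polynomial. But $P=\phi_\l^{-1}$ near $\infty$, contrary to (T2).
\end{proof}

\begin{lemma}\label{lem:continue}
Let $Y$ be a connected Riemann surface, let $\pi\colon Y\to\C$ be holomorphic and nonconstant, and let $u$ be harmonic on $Y$. If $g_i\circ\pi=u>0$ on a nonempty open set, then $g_i\circ\pi>0$ on all of $Y$.
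\end{lemma}

\begin{proof}
Let $U$ be a component of $\{g_i\circ\pi>0\}$ meeting the given open set. Then $g_i\circ\pi=u$ on $U$, and both functions vanish on $\partial U$. So $U$ is also a component of $\{u>0\}$. If $U\ne Y$, then $\partial U$ contains an analytic arc with $U$ on one side. Away from the critical points of $\pi$, its image is an analytic arc contained in $M_i$ with one side disjoint from $M_i$. This contradicts Lemma~\ref{lem:flat}.
\end{proof}

We let $\theta_i:=2\,\partial g_i/\partial t$. This is a nonzero holomorphic function on $\C\setminus M_i$, and $dg_i=\Re(\theta_i\,dt)$.

\begin{lemma}\label{lem:independent}
The following statements hold.
\begin{itemize}
\item[(a)] For $i\ne j$, the quotient $\theta_i/\theta_j$ is nonconstant on each component of $\C\setminus(M_i\cup M_j)$. In particular, so is $g_i-g_j$.
\item[(b)] If $b_1,b_2,b_3\in\R$ have sum $0$ and are not all $0$, then $\sum b_ig_i$ does not vanish identically on any component of $\C\setminus(M_1\cup M_2\cup M_3)$.
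\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose $\theta_i=c\,\theta_j$ on a component $W$, where necessarily $c\neq0$. Let $t_0\in\partial W$ and suppose $g_j(t_0)>0$. On a small disc around $t_0$, the real part of a suitable primitive of $c\,\theta_j$ agrees with $g_i$ on an open subset of $W$. Lemma~\ref{lem:continue} gives $g_i(t_0)>0$, which is impossible at a point of $\partial W$. By symmetry, $\partial W\subset M_i\cap M_j$. So $W$ is open and closed in each of the connected sets $\C\setminus M_i$ and $\C\setminus M_j$. Thus $M_i=M_j$, contrary to Lemma~\ref{lem:local}.

(b) By (a), we may assume that no $b_i$ is zero. After renumbering, a relation on a component $W$ reads $g_2=bg_1+(1-b)g_3$ with $0<b<1$. If $t_0\in\partial W$ and $g_2(t_0)>0$, then exactly one of $g_1,g_3$ vanishes at $t_0$. The relation expresses it on $W$ through two functions harmonic near $t_0$, contrary to Lemma~\ref{lem:continue}. So all three functions vanish on $\partial W$, and $M_1=M_2$ as before.
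\end{proof}

\section{Collisions at an archimedean place}\label{sec:arch}

This section is devoted to the following result.

\begin{proposition}\label{prop:arch}
For each $\epsilon>0$, only finitely many $t\in\C$ satisfy $g_1(t)=g_2(t)=g_3(t)\ge\epsilon$.
\end{proposition}

\subsection{Complexifying an arc}
Let $X=\PP^1(\C)$ if $e_1=e_2=e_3$, and let $X=\C$ otherwise. We set $g_i(\infty)=+\infty$. The differences $g_i-g_j$ extend continuously to $X$, and they are harmonic on $\Omega:=X\setminus(M_1\cup M_2\cup M_3)$. Their common zero set $\cK\subset X$ is compact.

Assume that Proposition~\ref{prop:arch} fails. Then $\cK$ has an accumulation point in $\Omega$. Near that point, $\{g_1=g_2\}$ is a finite union of analytic arcs, and $g_3-g_1$ is analytic on each. So $\cK\cap\Omega$ contains an analytic arc $\gamma\subset\C$. Let $W$ be the component of $\Omega$ containing $\gamma$. The meromorphic function
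\[
\rho:=\frac{\theta_3-\theta_1}{\theta_2-\theta_1}
\]
on $W$ is real on $\gamma$. If it were a constant $c$, then $g_3-g_1-c(g_2-g_1)$ would be constant on $W$ and zero on $\gamma$. So $\rho$ is nonconstant, by Lemma~\ref{lem:independent}(b).

A star will denote reflection in the real axis. Thus $W^*=\{\bar t\colon t\in W\}$, and
\[
g_i^*(s)=g_i(\bar s),\qquad \theta_i^*(s)=\overline{\theta_i(\bar s)},\qquad \rho^*(s)=\overline{\rho(\bar s)}.
\]
The equation $\rho(t)=\rho^*(s)$ defines a closed analytic curve in $W\times W^*$, which contains $\{(t,\bar t)\colon t\in\gamma\}$. Let $\cR$ be an irreducible component containing a subarc of this set. Neither $t$ nor $s$ is constant on $\cR$, and $\cR$ is invariant under $\iota(t,s):=(\bar s,\bar t)$.

The holomorphic forms $(\theta_i-\theta_j)\,dt+(\theta_i^*-\theta_j^*)\,ds$ vanish along the subarc, and hence on $\cR$. Integrating their real parts, we obtain
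\begin{equation}\label{eq:star}
(g_i-g_j)(t)+(g_i^*-g_j^*)(s)=0\qquad\text{for all }i,j.
\end{equation}
If the $e_i$ are not all equal, \eqref{eq:star} shows that $\cR$ is bounded. So in both cases the closure $\overline{\cR}$ in $X\times X$ is compact, and \eqref{eq:star} holds on it. We write $\partial\cR:=\overline\cR\setminus\cR$ and $\pi(t,s):=t$. The map $\pi|_{\cR}$ is open, and it is proper over any open set disjoint from $\pi(\partial\cR)$.

\subsection{The boundary of the curve}
We say that an index $i$ is \emph{free} at $(t_0,s_0)\in\partial\cR$ if both $g_i(t_0)$ and $g_i^*(s_0)$ are positive. Since $\cR$ is closed in $\Omega\times\Omega^*$, the three indices cannot all be free. If some index is free, then \eqref{eq:star} shows that for each $j$ at most one of $g_j(t_0)$, $g_j^*(s_0)$ vanishes.

\begin{lemma}\label{lem:two}
At most one index is free at a point of $\partial\cR$.
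\end{lemma}

\begin{proof}
Suppose $2$ and $3$ are free at $(t_0,s_0)$. Applying $\iota$ if necessary, we have $g_1(t_0)=0<g_1^*(s_0)$. By Lemma~\ref{lem:independent}(a), there are coordinates $x,y$ centered at $t_0,s_0$ and integers $p,q\ge1$ with
\[
(g_2-g_3)(t)+(g_2^*-g_3^*)(s)=\Re(x^p-y^q).
\]
On a small bidisc $B=\{|x|^p<\delta,\ |y|^q<2\delta\}$, the function $u=g_3(t)+(g_3^*-g_1^*)(s)$ is pluriharmonic. By \eqref{eq:star}, $g_1(t)=u>0$ on $\cR\cap B$, and $x^p-y^q$ is constant on each local branch of $\cR\cap B$.

Choose a branch so close to $(t_0,s_0)$ that this constant $c$ satisfies $|c|<\delta$. Let $Y$ be the irreducible component of $\{x^p-y^q=c\}\cap B$ containing it. Then $Y$ is proper over the $x$-disc, so it has a point above $t_0$. Lemma~\ref{lem:continue}, applied to the normalization of $Y$, gives $g_1(t_0)>0$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:one}
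No index is free at a point of $\partial\cR$.
\end{lemma}

\begin{proof}
Suppose $3$ is free at $(t_0,s_0)$. Then $1$ and $2$ are not, and we may assume $g_1(t_0)=0$. Exactly two of the six functions $g_j(t),g_j^*(s)$ vanish at $(t_0,s_0)$. Choose a bidisc $B$ around this point on which the other four are positive. Choose holomorphic functions $F_1,F_2$ on $B$ with
\[
\Re F_1=g_3(t)+(g_3^*-g_1^*)(s),\qquad
\Re F_2=\begin{cases}g_3(t)+(g_3^*-g_2^*)(s)&\text{if }g_2(t_0)=0,\\
(g_3-g_2)(t)+g_3^*(s)&\text{if }g_2^*(s_0)=0.\end{cases}
\]
On $\overline\cR\cap B$ we have $\Re F_1=g_1(t)$, while $\Re F_2$ equals $g_2(t)$ in the first case and $g_2^*(s)$ in the second. Both are positive on $\cR\cap B$. By Lemma~\ref{lem:two}, both vanish on $\partial\cR\cap B$. The Jacobian of $(F_1,F_2)$ is, respectively,
\[
\theta_3\cdot(\theta_1^*-\theta_2^*)\qquad\text{or}\qquad \theta_3\theta_3^*-(\theta_3-\theta_2)(\theta_3^*-\theta_1^*).
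\]
Neither is identically zero, by Lemma~\ref{lem:independent}(a). Let $Y\subset B$ be the zero locus of $dF_1\wedge dF_2$.

We claim that near some point $P\in\partial\cR\cap B$, the set $\cR$ is contained in an analytic curve.

First suppose there is $P\in\partial\cR\cap B$ outside $Y$. In the coordinates $\sqrt{-1}\,(F_1,F_2)$, the point $P$ lies in $\R^2$, and $\cR$ is closed in the complement of $\R^2$ near $P$. The claim follows by applying (T4) to the union of $\cR$ and its conjugate.

Now suppose $\partial\cR\cap B\subset Y$. Then $A:=(\cR\cap B)\setminus Y$ is closed in $B\setminus Y$. By (T5), the claim holds unless $\overline A$ contains a component $Y_0$ of $Y$. Near a point of $\cR$, the set $\overline A$ is a curve with no branch in $Y$. So such a $Y_0$ would lie in $\partial\cR$. Then $\pi(Y_0)$ is contained in $\partial M_1$, which has empty interior, and so $t$ is constant on $Y_0$. The equation $\Re F_1=0$ on $Y_0$ now makes $g_3^*-g_1^*$ constant on a disc, contrary to Lemma~\ref{lem:independent}(a). This proves the claim.

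One of the branches at $P$ of the curve given by the claim contains an open subset of $\cR$. On that subset, $g_1(t)=\Re F_1>0$. Lemma~\ref{lem:continue}, applied to a parametrization of the branch, gives $g_1>0$ at $\pi(P)$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:none}
We have $\pi(\partial\cR)\subset\cK$.
\end{lemma}

\begin{proof}
Let $(t_0,s_0)\in\partial\cR$ and let $I=\{i\colon g_i(t_0)=0\}$. By Lemma~\ref{lem:one}, $g_j^*(s_0)=0$ for $j\notin I$. If $|I|$ is $0$ or $3$, then $t_0\in\cK$ by \eqref{eq:star}. If $|I|=2$, then \eqref{eq:star} shows that $\iota(t_0,s_0)$ has $|I|=1$. So it suffices to exclude $I=\{1\}$, in which case
\begin{equation}\label{eq:type}
g_1(t_0)=0<g_2(t_0)=g_3(t_0),\qquad g_2^*(s_0)=g_3^*(s_0)=0.
\end{equation}

Choose a coordinate disc $D$ around $t_0$ on which $g_1<\min\{g_2,g_3\}$ and in which $\ell:=\{g_2=g_3\}$ is a union of diameters. Every point of $\partial\cR$ above $D$ satisfies \eqref{eq:type}, so it lies above $E:=M_1\cap\ell$. Hence $\pi(\cR)\cap D$ is a nonempty union of components of $D\setminus E$. In particular, it contains one of the sectors of $D\setminus\ell$.

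A sector contained in $\pi(\cR)$ misses $M_1$. By Lemma~\ref{lem:flat}, $E$ meets its two sides in sets of length zero, so the adjacent sectors also lie in $\pi(\cR)$. We conclude that $E$ has length zero and that $\cR$ is a finite branched covering over $D\setminus E$.

On the fiber of $\overline\cR$ above $t_0$ we have $s\in M_2^*$. By compactness, we may shrink $D$ so that $s$ is bounded on $\cR\cap\pi^{-1}(D)$. By (T6), the elementary symmetric functions of the values of $s$ on the fibers extend holomorphically to $D$. Thus $\overline\cR\cap\pi^{-1}(D)$ is an analytic curve.

Let $w\mapsto(t(w),s(w))$ parametrize one of its branches at $(t_0,s_0)$. The function $s(w)$ is nonconstant, and
\[
(g_2^*-g_3^*)(s(w))=(g_3-g_2)(t(w))
\]
is harmonic in $w$. So $g_2-g_3$ is harmonic near $\bar s_0$. Since $\bar s_0\in\partial M_2$, we get $\mu_2=\mu_3\ne0$ near $\bar s_0$, contrary to Lemma~\ref{lem:local}.
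\end{proof}

\subsection{Proof of Proposition~\ref{prop:arch}}
The open set $\pi(\cR)\subset\Omega$ is not contained in $\cK$, by Lemma~\ref{lem:independent}(a). By Lemma~\ref{lem:none}, it therefore contains a whole component $V$ of $X\setminus\cK$. The closure of $V$ in $X$ is compact, because it lies in $\pi(\overline\cR)$. The function $g_1-g_2$ is harmonic on $V$ and vanishes on the nonempty set $\partial V\subset\cK$. So it vanishes on $V$. This contradicts Lemma~\ref{lem:independent}(a) and proves the proposition. \qed

\section{Collisions at a non-archimedean place}\label{sec:nonarch}

\subsection{Relations among the B\"ottcher series}
We put $U_j:=\Phi_j/\Phi_1$ for $j=2,3$. By a \emph{monomial} we mean $U_2^{k_2}U_3^{k_3}$ with $(k_2,k_3)\in\Z^2\setminus\{0\}$.

\begin{lemma}\label{lem:monomial}
No monomial is a root of unity. If no monomial is constant, then $dU_2/U_2$ and $dU_3/U_3$ are linearly independent over the constants.
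\end{lemma}

\begin{proof}
If a monomial were a root of unity, then $k_2(g_2-g_1)+k_3(g_3-g_1)$ would vanish near $\infty$, contrary to Lemma~\ref{lem:independent}(b).

For the second assertion, put $x=1/t$ and write
\[
\frac{x}{U_j}\frac{dU_j}{dx}=\sum_{k\ge0}p_{j,k}x^k.
\]
By \eqref{eq:Phi}, $U_j$ is a constant times a power of $x$ times a series in $1+x\cO_S[[x]]$. So $p_{j,0}\in\Z$, and for $k\ge1$ the number $-p_{j,k}$ is the $k$-th power sum of the reciprocal roots of any sufficiently long truncation of that series. Hence
\[
p_{j,kp}\equiv p_{j,k}^p\pmod{\mathfrak p}
\]
for all $k\ge0$ and every prime $\mathfrak p\notin S$, where $p$ is the residue characteristic.

Since $U_2$ is nonconstant, some $p_{2,k}$ is nonzero. A linear dependence would give $c\in L$ with $p_{3,n}=c\,p_{2,n}$ for all $n$. Taking $n=k$ and $n=kp$, we find $c^p\equiv c\pmod{\mathfrak p}$ for almost all $\mathfrak p$. Then almost all rational primes split completely in $\Q(c)$, so $c\in\Q$. This makes a monomial constant.
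\end{proof}

\subsection{Local finiteness}
The Galois argument below is a local variant of the classical one for torsion points on curves \cite{Lan65}; compare \cite{Sch20}.

\begin{proposition}\label{prop:nonarch}
Let $v$ be a finite place and let $\epsilon>0$. Then the set
\[
T:=\{\l\in C_f(a_1,a_2,a_3)\colon g_{1,v}(\l)\ge\epsilon\}
\]
is finite.
\end{proposition}

\begin{proof}
We write $|\cdot|$ for $|\cdot|_v$, and we let $p$ be the residue characteristic.

\emph{Step 1: an affinoid containing $T$.} Fix $C>|d|^{-2}$. Choose $r_0$ such that $|a_i(t)|\ge CR(t)$ for all $i$ whenever $|t|\ge r_0$. Choose $r\in|L_v^\ast|$ with $r\ge CR(t)$ whenever $|t|\le r_0$. For $N$ large, $g_{i,v}(t)\ge\epsilon$ implies $|a_{i,N}(t)|\ge r$. Indeed, for $|t|\le r_0$ this follows from $G_{t,v}(z)\le\log\max\{|z|,R(t)\}$, and for $|t|\ge r_0$ we have $|a_{i,N}(t)|\ge C^{d^N}$. So $T$ is contained in
\[
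X:=\{t\in\PP^1(\C_v)\colon |a_{i,N}(t)|\ge r\text{ for }i=1,2,3\}.
\]
If the $e_i$ are not all equal, then $T$ is bounded, and we replace $X$ by its intersection with a very large closed disc defined over $L_v$.

In either case $X$ is the complement of finitely many open discs in $\PP^1$, so it is a connected affinoid. In a coordinate for which $X$ is bounded, every nonzero analytic function on $X$ is a polynomial times a unit \cite[\S2.2]{FvdP04}. Each $a_{i,N}(t)$ satisfies \eqref{eq:domain} on $X$. Hence
\[
u_j(t):=\frac{\phi_t(a_{j,N}(t))}{\phi_t(a_{1,N}(t))},\qquad j=2,3,
\]
are invertible analytic functions on $X$, defined over $L_v$. They equal $U_j^{d^N}$ where $|t|$ is large. For $\l\in T$, both $u_j(\l)$ are roots of unity of order dividing a power of $d$.

If some monomial is constant, then the corresponding product $u_2^{k_2}u_3^{k_3}$ is constant on $X$. By Lemma~\ref{lem:monomial} it is not a root of unity, so $T$ is empty. Otherwise $u_2$ is nonconstant, and the same lemma shows that
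\[
\rho:=\frac{du_3/u_3}{du_2/u_2}
\]
is a nonconstant meromorphic function on $X$, defined over $L_v$.

\emph{Step 2: the values of $\rho$ lie in one local field.} Let
\[
\chi\colon\operatorname{Gal}(\overline{L_v}/L_v)\longrightarrow\prod_{\ell\mid d}\Z_\ell^\times
\]
be the cyclotomic character. An integer greater than $1$ and prime to a finite set of primes $\ell$ topologically generates an open subgroup of the product of the corresponding groups $\Z_\ell^\times$. We apply this to the cardinality of the residue field and the primes $\ell\ne p$, and we use inertia for $\ell=p$. It follows that $\chi$ has open image. So the image contains an integer $m>1$. The elements $\sigma$ with $\chi(\sigma)=m$ topologically generate an open subgroup, whose fixed field $E$ is finite over $L_v$.

Consider the closed analytic subset
\[
Y:=\{(t,s)\in X\times X\colon u_2(s)=u_2(t)^m,\ u_3(s)=u_3(t)^m\}.
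\]
Being affinoid, it has finitely many isolated points. Through any other point there is a nonconstant formal arc $(t(w),s(w))$ in $Y$. Both coordinates are nonconstant because $u_2$ is. Differentiating the two equations logarithmically and dividing, we get $\rho(t(w))=\rho(s(w))$. So $\rho(t)=\rho(s)$ at every non-isolated point of $Y$.

If $\l\in T$ and $\chi(\sigma)=m$, then $(\l,\sigma\l)\in Y$. Therefore, for all but finitely many $\l\in T$, we have $\sigma(\rho(\l))=\rho(\l)$ for every such $\sigma$. That is, $\rho(\l)\in\PP^1(E)$.

\emph{Step 3: compactness.} Suppose $T$ is infinite. Since $\PP^1(E)$ is compact, there are distinct $\l_k\in T$ with $\rho(\l_k)\to\rho_0$. Inverting $\rho$ if necessary, assume $\rho_0\ne\infty$. Write $\rho=A/B$ with $A,B$ analytic on $X$. The nonzero function $A-\rho_0B$ tends to $0$ along $\l_k$. It is a polynomial times a unit, and units on $X$ are bounded below. So a subsequence of the $\l_k$ converges in $X$.

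Along this subsequence, the roots of unity $u_2(\l_k)$ converge. Distinct roots of unity are at distance at least $|p|$, so these values are eventually equal. But the nonconstant function $u_2$ takes each value only finitely often on $X$. This contradiction finishes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:collision}}
(1) Enlarge $S$ to contain the places above the given primes. Suppose $\l_k$ is a sequence of distinct $S$-integral elements of $C_f(a_1,a_2,a_3)$, and let $\epsilon>0$. The set $C_f(a_1,a_2,a_3)$ is stable under $\operatorname{Gal}(\Qbar/L)$, and the three functions $g_{i,v}$ agree on it. We apply Proposition~\ref{prop:arch} at each archimedean place and Proposition~\ref{prop:nonarch} at each finite place in $S$. For $k$ large we obtain
\[
g_{1,v}(\l')<\epsilon\qquad\text{for all }v\in S\text{ and all }\l'\in O(\l_k).
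\]
For $v\notin S$ we have $g_{1,v}(\l')=0$. By \eqref{eq:height}, $h_1(\l_k)=h_2(\l_k)\to0$. This contradicts Proposition~\ref{prop:equi}(b).

(2) By part (1), it suffices to show that every $\l\in C_f(a_1,a_2,a_3)$ is $S$-integral, for a suitable $S$. If $e_i\ne e_j$, this follows from the equality $e_i\log^+|\l|_v=e_j\log^+|\l|_v$ for $v\notin S$.

Otherwise, the hypothesis gives a monomial $U$ with leading term $1$. By Lemma~\ref{lem:monomial}, $U=1+bt^{-k}+\cdots$ with $b\ne0$ and $k\ge1$. Enlarge $S$ so that $b\in\cO_S^\times$. If $v\notin S$ and $|\l|_v>1$, then
\[
0<|U(\l)-1|_v=|\l|_v^{-k}<1.
\]
But $U(\l)$ is a root of unity whose order divides a power of $d$, and $v\nmid d$. This is impossible. \qed

\subsection{Collisions at different times}

\begin{proposition}\label{prop:real}
Assume hypothesis (I) of Theorem~\ref{thm:general}, and suppose $Z_f(a_1,a_2,a_3)$ is infinite. Then, after renumbering the points and replacing $a_2$ by an iterate, there are $t_0\in\C$ with $g_2(t_0)=g_3(t_0)>0$ and infinitely many $\l\in\C$, accumulating at $t_0$, such that:
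\begin{itemize}
\item[(i)] $g_2(\l)=g_3(\l)$ and $a_1(\l)\in J_\l$; and
\item[(ii)] $J_\l$ lies in a line or a circle.
\end{itemize}
\end{proposition}

\begin{proof}
Choose distinct $\l_k\in Z_f(a_1,a_2,a_3)$. By independence, we may assume that at most one point is preperiodic at each $\l_k$. After passing to a subsequence and renumbering, $h_1(\l_k)\le h_2(\l_k)\le h_3(\l_k)$. Then there are $m_k\ge0$ such that $a_{2,n+m_k}(\l_k)=a_{3,n}(\l_k)$ for large $n$. Moreover, either $h_1(\l_k)=0$, or there is $l_k\ge0$ such that $a_{1,n+l_k}(\l_k)=a_{2,n}(\l_k)$ for large $n$.

We use the following consequence of \eqref{eq:height}, as in \cite[Proposition~5.4.1]{GS26}. If $h_j(\l_k)=d^{n_k}h_i(\l_k)$ and $n_k\to\infty$, then
\[
d^{n_k}\left(e_ih(\l_k)-O(1)\right)\le e_jh(\l_k)+O(1).
\]
So $h(\l_k)$ is bounded, and therefore $h_i(\l_k)\to0$.

If $m_k$ were unbounded, then $h_2$ and $h_1$ would both tend to $0$ along a subsequence, contrary to Proposition~\ref{prop:equi}(b). So we may assume that $m_k=m$ is constant. If $l_k$ took some value $l$ infinitely often, then $C_f(a_{1,l+m},a_{2,m},a_3)$ would be infinite. This contradicts Theorem~\ref{thm:collision}(2), which applies by (I). Hence $h_1(\l_k)\to0$.

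Replace $a_2$ by $a_{2,m}$. Then $g_2=g_3$ on every $O(\l_k)$, so Proposition~\ref{prop:equi}(a) gives
\begin{equation}\label{eq:wall}
g_2=g_3\quad\text{on }\partial M_1.
\end{equation}

Suppose that $g_2=0$ on $\partial M_1$. By (I) and \eqref{eq:Phi}, the function $g_2/e_2-g_1/e_1$ extends harmonically across $\infty$, with value $0$ there. It is subharmonic on $\PP^1(\C)\setminus M_1$ and zero on the boundary, so it vanishes identically there. By the maximum principle, $g_2$ also vanishes on $M_1$. Thus $M_1=M_2$, contrary to Lemma~\ref{lem:local}.

So there is $t_0\in\partial M_1$ with $g_2(t_0)=g_3(t_0)>0$. Near $t_0$, the set $\ell=\{g_2=g_3\}$ is a smooth curve except possibly at $t_0$, and it contains $\partial M_1$ by \eqref{eq:wall}. Let $\l\ne t_0$ be any nearby parameter at which $a_1$ is prerepelling. Then $\l\in\partial M_1$, so (i) holds.

Let $\tau$ and the limit $\psi$ be given by Lemma~\ref{lem:rescale} at $\l$. The function $G_\l\circ\psi$ is a locally uniform limit of multiples of $g_1(\l+\tau^{-n}w)$. These are harmonic off the curves $\tau^n(\ell-\l)$, which converge to a line along a subsequence. So $\psi^{-1}(J_\l)$ lies on a line. Since $\psi$ omits at most one value and $J_\l$ is perfect, (T3) gives (ii).
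\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}
If two points are dependent, then (A) holds for infinitely many parameters. If the points are pairwise independent, then Proposition~\ref{prop:real} and hypothesis (II) show that $Z_f(a_1,a_2,a_3)$ is finite. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
Here the $a_i$ are again the given constants, and we put $A_i:=a_i^d$. If two of the $A_i$ coincide, then $Z_f(a_1,a_2,a_3)$ is infinite by Theorem~\ref{thm:BD}. So assume they are distinct. The points are then pairwise independent, by the same theorem. The family is non-exceptional, and (I) holds because every $a_{i,n}$ with $n\ge1$ is monic.

Suppose $J_\l$ lies in a line or a circle. That line or circle is unique, so it is invariant under multiplication by the $d$-th roots of unity. If it is a circle, it is centered at $0$. Its image under $f_\l$ is a circle centered at $\l$ which also contains $J_\l$, so $\l=0$. A line is possible only for $d=2$. Thus (II) holds for $d\ge3$, and Theorem~\ref{thm:general} applies.

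Now let $d=2$, and suppose $Z_f(a_1,a_2,a_3)$ is infinite. If $J_\l$ lies in a line $\omega\R$, then this line contains the ray $\l+\omega^2\R_{\ge0}$, so $\omega$ and $\l$ are real. It is classical that $J_\l\subset\R$ exactly when $\l\in(-\infty,-2]$, and that every non-real point then escapes.

Put $\gamma_j(t):=G_t(t+A_j)$. By Proposition~\ref{prop:real}, after renumbering, $A_1$ is real, and there are $m\ge0$ and $t_0\le-2$ such that
\begin{equation}\label{eq:real}
2^m\gamma_2=\gamma_3>0
\end{equation}
holds at $t_0$ and on a set of real parameters accumulating at $t_0$. By analyticity, it holds on a real interval around $t_0$. We note that a harmonic function near $t_0$ which vanishes on $\R$ and is invariant under $t\mapsto\bar t$ is zero, by the Schwarz reflection principle. There are three cases.

If $A_2$ and $A_3$ are both real, then $2^m\gamma_2=\gamma_3$ on a disc. This contradicts Lemma~\ref{lem:independent}(a).

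If $A_2$ is real and $A_3$ is not, then $\gamma_3+\gamma_3^*=2\cdot2^m\gamma_2$ on a disc. This contradicts Lemma~\ref{lem:independent}(b) for the pairwise independent points $f_t^m(t+A_2)$, $t+A_3$ and $t+\overline{A_3}$. The case in which $A_3$ is real and $A_2$ is not is handled in the same way.

Finally, suppose neither is real. Then $\gamma_2$ and $\gamma_3$ are positive and analytic on $(-\infty,-2]$, so \eqref{eq:real} holds on this whole ray. From \eqref{eq:bottcher} we compute
\[
\gamma_j(t)=\log|t|+\Re\left(\frac{A_j+\frac12}{t}-\frac{\frac12A_j^2+A_j+\frac14}{t^2}\right)+O(|t|^{-3}).
\]
Letting $t\to-\infty$, we get $m=0$, $\Re A_2=\Re A_3$ and $\Re(A_2^2)=\Re(A_3^2)$. Since $A_2\ne A_3$, it follows that $A_3=\overline{A_2}$. As $A_1$ is real, this is the case excluded in Theorem~\ref{thm:main}. \qed

\end{document}
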